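\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\TT}{\mathbf T}
\newcommand{\K}{{\mathcal K}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\eps}{{\epsilon}}

\begin{document}

\title[Stable mixing under nonlinear kicks]
{Stable mixing and decay of correlations for cat maps with nonlinear kicks in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A matrix $h\in SL(N,\Z)$ acts ergodically on the torus $\TT=\R^N/\Z^N$ precisely when none of its eigenvalues is a root of unity. Such a cat map is mixing, and the correlations of H\"older observables decay exponentially \cite{Lind}. For $N\geq 4$ it need not be hyperbolic: in the splitting $\R^N=E^s\oplus E^c\oplus E^u$ by eigenvalues of modulus less than, equal to and greater than one, the center $E^c$ can be nontrivial. We show that mixing survives, in a quantitative form, under nonlinear time-dependent perturbations which need not be small. We also show that exponential decay does not survive if $E^c\neq0$.

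The perturbations are the kicked systems of Polterovich and Rudnick \cite{PR1,PR2}. Given volume preserving diffeomorphisms $\Phi=\{\phi_1,\phi_2,\dots\}$ of $\TT$ and an integer period $t\geq1$, put
\begin{equation}\label{kicked}
f^{(n)}=f^{(n)}(t)=\phi_nh^t\cdots\phi_2h^t\phi_1h^t .
\end{equation}
This system is called {\em mixing} if for all $F_1,F_2\in L^2(\TT)$ the correlations
$$
C(F_1,F_2;f^{(n)})=\int_\TT (F_1\circ f^{(n)})\,F_2-\int_\TT F_1\int_\TT F_2
$$
tend to zero. We write $E^{cs}=E^c\oplus E^s$ and $E^{cu}=E^c\oplus E^u$.

\begin{defin}\label{def: admissible}
The sequence $\Phi$ is admissible if the $\phi_i$ are $C^2$, are homotopic to the identity, have uniformly bounded first and second derivatives, and the angles
$$
\angle(D\phi_i(x)E^u,E^{cs}),\qquad \angle(D\phi_i(x)E^{cu},E^s)
$$
are bounded away from zero uniformly in $i$ and $x$. We call $h$ stably mixing if for every admissible $\Phi$ there is $t_0$ such that \eqref{kicked} is mixing for all $t\geq t_0$.
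\end{defin}

The angle condition holds, for example, if $\norm{D\phi_i-I}\leq 0.99$ in a Euclidean norm for which the splitting is orthogonal. No relation between different kicks is assumed.

\begin{thm}\label{thm: mixing}
An element $h\in SL(N,\Z)$ is stably mixing if and only if it is ergodic. In that case there is $\delta=\delta(h)>0$ such that $t_0=1$ works for every admissible $\Phi$ with $\sup_i\norm{D\phi_i-I}\leq\delta$.
\end{thm}

The necessity is seen by taking trivial kicks. The sufficiency follows from our main result, an estimate on the rate of mixing. Put $\norm{G}_{\Lip}=\sup|G|+\Lip(G)$, and measure how well an observable is mixed by the dual norm
$$
\norm{F}_*=\sup\Big\{\Big|\int_\TT FG\Big| : \norm{G}_{\Lip}\leq1\Big\}.
$$

\begin{thm}\label{thm: decay}
Let $h$ be ergodic. There is $p=p(h)<\infty$ such that for $\Phi$ and $t\geq t_0$ as in Theorem~\ref{thm: mixing}, and every $F\in L^2(\TT)$ of mean zero,
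$$
\sum_{n\geq1}\norm{F\circ (f^{(n)})^{-1}}_*^p\leq C\norm{F}_2^p .
$$
The constant $C$ depends only on $h$, $t$ and the bounds in Definition~\ref{def: admissible}.
\end{thm}

Thus for a Lipschitz $F_1$ and any $F_2\in L^2$, the correlations lie in $\ell^p$, and they exceed $\theta$ at no more than $O(\theta^{-p})$ moments of time. It also follows that almost every trajectory is equidistributed with a power saving (\S\ref{sec: proof}).

For hyperbolic $h$ and small smooth kicks, exponential decay is known to persist \cite{Ba,DFGV}. For all other ergodic $h$, the polynomial order of Theorem~\ref{thm: decay} is the correct one:

\begin{thm}\label{thm: slow}
Let $h$ be ergodic but not hyperbolic. Fix $t\geq1$ and $r\geq2$.

{\rm (i)} For every large $n$ there are smooth kicks $\phi_1,\dots,\phi_n$ at $C^r$-distance $O(1/n)$ from the identity, and a nontrivial character $F$ of $\TT$, such that $\norm{F\circ(f^{(j)})^{-1}}_*\geq cn^{-r-1}$ for all $j\leq n$. Here $c>0$ is independent of $n$.

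{\rm (ii)} Let $a_n>0$ decay faster than every power of $n$. There is a sequence of kicks, arbitrarily $C^r$-close to the identity and converging to it in $C^\infty$, and there are $F_1,F_2\in C^\infty(\TT)$, such that
$$
\limsup_{n\to\infty}|C(F_1,F_2;f^{(n)})|/a_n=\infty .
$$
\end{thm}

Polterovich and Rudnick \cite{PR2} characterized stable mixing for $N=2$ and linear kicks with bounded traces. Their tool, quasi-morphisms of $SL(2,\Z)$, is unavailable for $N\geq3$, and they asked about higher dimensions. Our class of kicks does not contain theirs. It is a nonlinear counterpart of the one in a remark of Burago and Kazhdan, recorded in \cite{PR2}, on kicks which do not exchange the stable and unstable directions.

The case of one small kick, repeated at every step, belongs to the theory of stable ergodicity. Hirsch, Pugh and Shub \cite{HPS} asked whether all ergodic toral automorphisms are stably ergodic. Rodriguez Hertz \cite{RH} proved this for pseudo-Anosov automorphisms with $\dim E^c=2$. Argentieri and Ulliana \cite{AU} recently proved it whenever $\dim E^c=2$, for $C^{22}$-small perturbations. These proofs use KAM theory and the qualitative Hopf argument of \cite{PS,BW}, and provide no rate. This special case of Theorem~\ref{thm: decay} gives mixing, with $\ell^p$ correlations, for every volume preserving $C^2$ diffeomorphism which is $C^1$-close to an ergodic $h$. The dimension of the center is unrestricted, and the bound is uniform on $C^2$-bounded sets.

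The proof combines a quantitative Hopf argument with a topological statement. Call $v\in\R^N$ {\em Diophantine} if for some $c,\nu>0$ we have $|\ell\cdot v|\geq c|\ell|^{-\nu}$ for all $0\neq\ell\in\Z^N$. The following ``sweeping theorem'' says that a motion which roughly follows $v$ joins any two points of the torus in polynomial time, with a {\em bounded} number of small jumps.

\begin{thm}\label{sweeping}
Let $v$ be Diophantine. There is $K=K(v)$ with the following property. Let $q\geq2$ be an integer, and let $\psi_\tau:\R^N\to\R^N$, $0\leq\tau\leq q^K$, be a homotopy which starts at the identity, commutes with integer translations, and satisfies
$$
|\psi_\tau(x)-x-\tau v|_\infty\leq q \quad\text{for all }x,\tau .
$$
Then for any $x,y\in\R^N$ there are points $x_0,\dots,x_N=y$ and times $\tau_1,\dots,\tau_N$ such that $x_0$ is within $1/q$ of $x+\Z^N$, and $|x_i-\psi_{\tau_i}(x_{i-1})|_\infty\leq1/q$ for $i=1,\dots,N$.
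\end{thm}

We apply this to motion along unstable leaves. It implies that an observable which is almost constant on both stable and unstable leaves looks the same in the center direction at all points, up to linear maps of small distortion. A pigeonhole argument then shows that it is weakly close to a constant.

Two ideas come from \cite{RH}: long paths distort the center only by a small power of their length, and topology can be used to show that such paths are dense. The boxes over which we average are relatives of the juliennes of \cite{PS,BW}. No results of these papers are used.

We do not obtain a decay rate valid at {\em every} moment for two H\"older observables. Nor do we know whether a small constant kick can destroy exponential decay, since the kicks in Theorem~\ref{thm: slow} vary with time.

\section{The sweeping theorem}

\subsection{Background on cycles}
In this section $|\cdot|$ is the maximum norm, and chains have coefficients in $\Z/2$. Cut $\R^N$ into cubes with vertices in $q^{-1}\Z^N$ and side $1/q$. For a subgroup $\Gamma\subset\Z^N$ of rank $k$, the quotient $X=\R^N/\Gamma$ inherits a cell structure, and $H_k(X)=\Z/2$. A cellular $k$-cycle is {\em essential} if it represents the nonzero class. Integer translations preserve this class.

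Let $S$ be translation by an integer vector outside the real span of $\Gamma$, and put $X'=X/\langle S\rangle$. The sequence
$$
0\to C_*(X)\xrightarrow{1+S}C_*(X)\to C_*(X')\to0
$$
is exact (cf.\ \cite{Mi}). Its connecting homomorphism shows the following.

\smallskip
$(*)$ {\em If $\gamma$ is an essential $k$-cycle and $\partial\gamma'=(1+S)\gamma$, then $\gamma'$ projects to an essential $(k+1)$-cycle in $X'$.}

\subsection{Proof of the sweeping theorem}
Let $Z_0$ be the union of the closed cubes which meet $x+\Z^N$. Let $Z_{k+1}$ be the union of the closed cubes which meet $\bigcup_\tau\psi_\tau(Z_k)$. These are increasing periodic subcomplexes, and we must show that $Z_N=\R^N$. For an integer $D$, write $Z_k(D)$ for the image of $Z_k\cap[-D,D]^N$ in the quotient under consideration.

We shall find an integer $A=A(v)$ such that, with $K=A^N$ and $D_k=q^{A^k}$, the following holds for $k=0,\dots,N$:

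\smallskip
{\em There is a subgroup $\Gamma_k\subset\Z^N$, generated by $k$ independent vectors of norm at most $D_k$, and an essential $k$-cycle in $\R^N/\Gamma_k$ carried by $Z_k(D_k)$.}
\smallskip

For $k=N$ this proves the theorem, since an essential $N$-cycle on an $N$-torus contains every $N$-cell. For $k=0$ we take a vertex. Suppose that $\gamma$ is such a cycle for some $k<N$, and put $D=D_k$. Call a quantity {\em polynomial} if it is bounded by a power of $D$ whose exponent depends only on $v$. Since $D\geq q\geq2$, constant factors are harmless.

{\bf Step 1: a new direction.} The complex $Z_{k+1}(3D)$ has at most $M=(13D^2)^N$ cells. By Cramer's rule, there is a nonzero $\ell\in\Z^N$ of polynomial norm which is orthogonal to $\Gamma_k$. Since $v$ is Diophantine, there is a polynomial integer $H\geq M$ with $N|\ell|/H<|\ell\cdot v|$. Dirichlet's theorem gives an integer $1\leq\tau\leq H^N$ and $n\in\Z^N$ with $|\tau v-n|\leq1/H$. Then $\ell\cdot n\neq0$, so $n$ is outside the span of $\Gamma_k$. Let $S$ be translation by $-n$.

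{\bf Step 2: a relation.} The time $M\tau$ is polynomial, so it is at most $q^K$ if $A$ is large enough. For $j=0,\dots,M$, the map $S^j\psi_{j\tau}$ of $\R^N/\Gamma_k$ moves points by at most $q+1$. It therefore sends $Z_k(D)$ into $Z_{k+1}(3D)$. The $M+1$ images of the class of $\gamma$ in $H_k(Z_{k+1}(3D))$ are linearly dependent.

On $Z_k(D)$, the map $S^j\psi_{j\tau}$ is homotopic to $S^j$ through the maps $S^j\psi_{\tau'}$, $0\leq\tau'\leq j\tau$. These homotopies stay in $Z_{k+1}(D')$ for a polynomial $D'$. Hence there are a nonzero polynomial $Q$ over $\Z/2$, of degree at most $M$, and a cellular chain $\gamma_1$ in $Z_{k+1}(D')$, such that
$$
Q(S)\gamma=\partial\gamma_1 .
$$

{\bf Step 3: closing up.} Write $Q(S)=(1+S)^iQ_1(S)$ with $Q_1(1)=1$. The cycle $Q_1(S)\gamma$ is essential. Take a power of two $e$ with $M\leq e<2M$. In characteristic two we have $(1+S)^e=1+S^e$, and so
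$$
\partial\big((1+S)^{e-i}\gamma_1\big)=(1+S^e)\,Q_1(S)\gamma .
$$
By $(*)$, the chain $(1+S)^{e-i}\gamma_1$ projects to an essential cycle modulo $\Gamma_{k+1}=\Gamma_k\oplus\Z en$. It is carried by $Z_{k+1}(D'+e|n|)$. Both $e|n|$ and $D'$ are polynomial, with exponents independent of $A$. Choosing $A$ large enough completes the induction. \qed

\subsection{A Diophantine unstable vector}
The next lemma is a variant of an observation of Katznelson \cite{Ka}. It is the only place where ergodicity enters the proof of Theorem~\ref{thm: decay}.

\begin{lem}\label{lem: dioph}
If $h$ is ergodic, then $E^u$ contains a Diophantine vector.
\end{lem}

\begin{proof}
The smallest rational subspace $V$ containing $E^u$ is $h$-invariant. On $\R^N/V$, the map $h$ is given by an integer matrix whose eigenvalues are nonzero and have modulus at most one. By Kronecker's theorem they are roots of unity, so $V=\R^N$.

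Take a basis $v_1,\dots,v_j$ of $E^u$ with coordinates in a real number field. Take a real algebraic number $\vartheta$ of degree at least $j$ over this field, and put $v=\sum\vartheta^{i-1}v_i$. An integer vector orthogonal to $v$ is orthogonal to every $v_i$, and hence vanishes. So the coordinates of $v$ are algebraic and rationally independent. Taking the norm of $\ell\cdot v$ gives the Diophantine inequality.
\end{proof}

\section{Mixing and decay of correlations}

\subsection{Invariant cones}
From now on $h$ is ergodic. Let $0<\eps<1/2$ be a number, depending only on $h$, which will be specified in \S\ref{sec: coord}. Choose $\Lambda_0=\Lambda_0(h)>1$ and a Euclidean norm for which $E^s,E^c,E^u$ are orthogonal and
$$
\norm{h|_{E^s}},\ \norm{h^{-1}|_{E^u}}\leq\Lambda_0^{-2},\qquad
\norm{h^{\pm1}|_{E^c}}\leq\Lambda_0^{\eps/2}.
$$
Only the norm on $E^c$ has to depend on $\eps$. So $\norm{h^{\pm1}}\leq\Lambda_0^{b-1}$ for some $b=b(h)$ independent of $\eps$. Let $\pi^*$ be the orthogonal projection to $E^*$, and put
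$$
\K^*=\{w:|w-\pi^*w|\leq|\pi^*w|/100\}.
$$
Call a matrix $D$ {\em $\Lambda$-good} if it has the following properties:
\begin{itemize}
\item $\norm{D^{\pm1}}\leq\Lambda^b$;
\item $D$ maps each of $\K^u$ and $\K^{cu}$ into itself, and
$$
|\pi^uDw|\geq\Lambda|\pi^uw|\ \text{ on }\K^u,\qquad
|\pi^{cu}Dw|\geq\Lambda^{-\eps}|\pi^{cu}w|\ \text{ on }\K^{cu};
$$
\item $D^{-1}$ satisfies the previous condition with $s$ in place of $u$.
\end{itemize}

Every matrix close to $h$ is $\Lambda_0$-good. This determines $\delta(h)$. For such small kicks we may assume that $t=1$, by inserting trivial kicks, and we put $g_j=\phi_jh$ and $\Lambda=\Lambda_0$.

For a general admissible sequence, write $t=t_1+t_2$ with $|t_1-t_2|\leq1$, and put $g_j=h^{t_1}\phi_jh^{t_2}$ and $\Lambda=\Lambda_0^t$. Then $Dg_j(x)$ is $\Lambda$-good for large $t$. Indeed, $h^{t_2}$ maps $\K^u$ into an exponentially narrow cone around $E^u$. By the angle condition, $D\phi_j$ decreases the $E^u$-component of vectors in this cone by at most a bounded factor, and keeps them at a definite angle from $E^{cs}$. Then $h^{t_1}$ returns them to $\K^u$. The bounded factor is absorbed by the slack in the rates. The same argument applies to $\K^{cu}$, and also to $Dg_j^{-1}$, since the angle condition is symmetric under time reversal. Here $g_n\cdots g_1=h^{t_1}f^{(n)}h^{-t_1}$, and this conjugation changes $\norm{\cdot}_*$ by a bounded factor.

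In both cases it suffices to prove Theorem~\ref{thm: decay} for $g_n\cdots g_1$. We lift the $g_j$ to $\R^N$, so that $g_j-h^t$ is periodic. It is enough to bound the partial sums uniformly. We may therefore set $g_j=h^t$ for $j\leq0$ and for all large $j$, provided that our constants do not depend on where the sequence is cut. Below, $C$ and the constants in $O(\cdot)$ depend only on $h$, $t$ and the bounds in Definition~\ref{def: admissible}.

\subsection{Stable and unstable leaves}
Fix a moment of time. For a point $x$ at this moment, let $x_j=g^j(x)$ be its position $j$ steps later, where $j\in\Z$. Pushing forward from the remote past the planes parallel to $E^u$, we get a $C^2$ foliation $W^u$ with tangent spaces $E^u(x)$. Pushing forward $E^{cu}$, we get subspaces $E^{cu}(x)$. Pulling back from the remote future, we similarly get $W^s$, $E^s(x)$ and $E^{cs}(x)$. Put $E^c(x)=E^{cs}(x)\cap E^{cu}(x)$.

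We obtain a periodic invariant splitting $E^s(x)\oplus E^c(x)\oplus E^u(x)$. Its projections $\Pi^s_x,\Pi^c_x,\Pi^u_x$ are uniformly bounded. For $j\geq0$,
\begin{equation}\label{rates}
\begin{aligned}
\norm{Dg^j|_{E^s(x)}},\ \norm{Dg^{-j}|_{E^u(x)}}&\leq2\Lambda^{-j},\\
\norm{Dg^j|_{E^{cs}(x)}},\ \norm{Dg^{-j}|_{E^{cu}(x)}}&\leq2\Lambda^{\eps j}.
\end{aligned}
\end{equation}
A connected, properly embedded submanifold of dimension $\dim E^*$ which is tangent to $\K^*$ is the graph of a $\frac1{100}$-Lipschitz map on $E^*$, because $\pi^*$ restricts to a covering. In particular, the leaves of $W^u$ and $W^s$ are such graphs. In the coordinate $\pi^u$, each step expands distances on unstable leaves by a factor of at least $\Lambda$.

\begin{lem}\label{lem: leaves}
{\rm (i)} The splitting is uniformly H\"older, with exponent $\beta=1/(4b+2)$.

{\rm (ii)} If $x'\in W^u(x)$ and $|x'-x|\leq R$, where $R\geq1$, then $|\pi^{cs}(x'-x)|\leq CR^\eps$.
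\end{lem}

\begin{proof}
(i) This is the standard argument, cf.\ \cite[Ch.~6]{BS}. The chain rule gives $\norm{Dg^j(x)-Dg^j(x')}\leq C\Lambda^{2bj}|x-x'|$. For $0<|x-x'|\leq1$, take the largest $j$ with $\Lambda^{(2b+1)j}|x-x'|\leq1$. A unit vector $w\in E^{cs}(x)$ then satisfies $|Dg^j(x')w|\leq C\Lambda^{\eps j}$. By \eqref{rates}, its $E^u(x')$-component is at most $C\Lambda^{(\eps-1)j}\leq C|x-x'|^\beta$. A unit vector $w\in E^s(x)$ satisfies $|Dg^j(x')w|\leq C\Lambda^{-j}$, so its $E^{cu}(x')$-component has the same bound. Now reverse time.

(ii) The differences $\Delta_j=x_j'-x_j$ satisfy $\Delta_{j+1}=h^t\Delta_j+O(1)$. For the least $j$ with $\Lambda^j\geq R$ we have $|\Delta_{-j}|\leq2$. Since $\norm{h^t|_{E^{cs}}}\leq\Lambda^\eps$, it follows that $|\pi^{cs}\Delta_0|\leq C\Lambda^{\eps j}$.
\end{proof}

\subsection{Observables which are almost constant on leaves}
We view observables as real periodic Borel functions on $\R^N$. Call $G$ {\em $\theta$-Lipschitz along $W^u$} if $|G(x)-G(x')|\leq\theta|\pi^u(x-x')|$ whenever $x'\in W^u(x)$, and similarly for $W^s$. The following proposition is proved in \S\ref{sec: profiles}.

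\begin{prop}\label{prop: key}
There are $\eps>0$ and $a\geq1$, depending only on $h$, such that the following holds at every moment of time and for every $L\geq C$. Let $F,F^u,F^s$ be observables bounded by $1$. Suppose that $F^u$ and $F^s$ are $L^{-a}$-Lipschitz along $W^u$ and $W^s$ respectively, and that
$$
\norm{F-F^u}_*\leq L^{-a},\qquad\norm{F-F^s}_*\leq L^{-a}.
$$
Then $\norm{F-\int_\TT F}_*\leq C/L$.
\end{prop}

\subsection{Proof of Theorems~\ref{thm: mixing} and \ref{thm: decay}}\label{sec: proof}
We verify the hypotheses of Proposition~\ref{prop: key} at most times by an energy increment, as in the weak regularity lemma \cite{FK}. Assume first that $|F|\leq1$, and let $F_n$ be $F$ transported from time $0$ to time $n\in\Z$. Let $\mathcal C_n$ be the set of observables bounded by $1$ which are $1$-Lipschitz along $W^u$ at time $n$. Put
$$
d_n=\inf_{G\in\mathcal C_n}\norm{F_n-G}_2^2\in[0,1].
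$$
One step of the evolution preserves volume and divides the Lipschitz constant along $W^u$ by $\Lambda$. Hence $d_n$ is nonincreasing.

Put $\theta=L^{-a}$, and let $j=O(\log L)$ satisfy $\Lambda^{-j}\leq\theta$. Since $\sum_n(d_{n-j}-d_n)\leq j$, we have $d_{n-j}<d_n+\theta^2$ for all but $j\theta^{-2}$ values of $n$. For such an $n$, transport a nearly optimal element of $\mathcal C_{n-j}$ to time $n$. The result $F^u$ is $\theta$-Lipschitz along $W^u$, and $\norm{F_n-F^u}_2^2<d_n+\theta^2$.

Let $\norm{G}_{\Lip}\leq1$. The function $F^u+\theta G$, truncated to $[-1,1]$, lies in $\mathcal C_n$, and truncation does not increase its distance to $F_n$. Therefore
$$
d_n\leq\norm{F_n-F^u-\theta G}_2^2\leq d_n+2\theta^2-2\theta\int_\TT(F_n-F^u)G .
$$
This gives $\norm{F_n-F^u}_*\leq\theta$. Reversing time, we construct $F^s$. By Proposition~\ref{prop: key}, we get $\norm{F_n-\int F}_*\leq C/L$ for all but $O(L^{2a}\log L)$ values of $n$.

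Now let $\norm{F}_2=1$ and $\int F=0$. Truncating $F$ at height $L^{1/2}$ changes it by at most $L^{-1/2}$ in $L^1$. Hence $\norm{F_n}_*\leq CL^{-1/2}$ for all but $O(L^{2a}\log L)$ values of $n$. Since always $\norm{F_n}_*\leq1$, Theorem~\ref{thm: decay} follows with any $p\geq4a+1$. Lipschitz functions are dense in $L^2$, so Theorem~\ref{thm: mixing} follows as well. \qed

\medskip
\noindent{\bf Remark.} Take $p$ to be an integer, and let $G$ be Lipschitz of mean zero. Duality and H\"older's inequality give
$$
\Big\lVert\sum_{j\leq n}G\circ f^{(j)}\Big\rVert_2\leq Cn^{1-1/p}\norm{G}_{\Lip}.
$$
By Chebyshev's inequality and the Borel--Cantelli lemma along $n=k^p$, these sums are $O(n^{1-1/(4p)})$ at almost every point.

\section{Profiles in the center direction}\label{sec: profiles}

In this section we prove Proposition~\ref{prop: key}. Put $d=\dim E^c$.

\subsection{Almost homogeneous functions}
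Say that a measurable function $P':\R^d\to[-1,1]$ is {\em $(L,\kappa)$-similar} to another such function $P$ if there is a matrix $M$ with $\norm{M^{\pm1}}\leq L$ such that
\begin{equation}\label{similar}
\Big|\int\big(P'(M\xi)-P(\xi)\big)k(\xi)\,d\xi\Big|\leq L^{-\kappa}\norm{k}_{\Lip}
\end{equation}
for all $k$ supported in the unit ball.

\begin{lem}\label{lem: homog}
There is $\kappa=\kappa(d)\geq1$ such that the following holds for large $L$. Let $\mathcal P$ be a family of such functions which is closed under translations, and in which every member is $(L,\kappa)$-similar to every member. Then there is a probability density $k_0$, supported in the unit ball, such that the numbers $\int Pk_0$, $P\in\mathcal P$, differ by at most $C/L$.
\end{lem}

\begin{proof}
For $d=0$ the functions are numbers and there is nothing to prove. Otherwise put $\rho=L^{-4d-16}$ and fix $P\in\mathcal P$. For $y\in\R^d$, let $M_y$ be the matrix in \eqref{similar} for $P'=P(y+\cdot)$. We argue in three steps.

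1) We find a nondegenerate simplex at whose vertices $M_y$ is almost the same. Choose an integer $n_0=n_0(d)$ so that, when the unit cube is cut into $n_0^d$ equal cubes, the $1/n_0$-neighborhood of any hyperplane meets at most half of them. Divide the matrices of norm at most $L$ into fewer than $2^J$ classes of diameter at most $\rho$, where $J=O_d(\log L)$.

Take a cube of side $\sqrt\rho$, and subdivide it $J$ times in the above way. There is a set $Y$, consisting of more than a $2^{-J}$ fraction of the centers of the final cubes, such that all $M_y$, $y\in Y$, lie in one class. So for some cube in the hierarchy, $Y$ meets more than half of its children. Write the side of this cube as $r\sqrt\rho$, where $n_0^{-J}\leq r\leq1$. In it we can successively choose $y_0,\dots,y_d\in Y$, each at distance at least $r\sqrt\rho/n_0$ from the affine span of the previous ones. Write $M_i=M_{y_i}$, and put
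$$
w_i=M_0^{-1}(y_i-y_0)/r .
$$
Then $|w_i|\leq CL\sqrt\rho$. Moreover, every unit vector is a linear combination of $w_1,\dots,w_d$ with coefficients $O(L/\sqrt\rho)$.

Since $1/r$ is at most a power of $L$ depending only on $d$, we can fix $\kappa(d)$ so that $L^{-\kappa}(4L/r)^{d+1}\leq\rho$. Then \eqref{similar} remains true, with $\rho$ in place of $L^{-\kappa}$, after both functions are rescaled by $r$ or by $r/(4L)$.

2) We show that $P_1(\xi)=P(r\xi)$ is weakly almost constant near the origin. Let $k$ be a $C^2$ function supported in the ball of radius $1/2$. Let $k_i$ be the push-forward of the density $k$ under $\xi\mapsto w_i+M_0^{-1}M_i\xi$. Using similarity first at $y_i$ and then at $y_0$, we get, up to errors $O(\rho\norm{k}_{\Lip})$,
$$
\int P_1k\approx\int P(y_i+rM_i\xi)k(\xi)\,d\xi=\int P(y_0+rM_0\xi)k_i(\xi)\,d\xi\approx\int P_1k_i .
$$
Since $\norm{M_0^{-1}M_i-I}\leq L\rho$, Taylor's formula gives
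$$
k_i=k-\partial_{w_i}k+O(L^2\rho\norm{k}_{C^2}).
$$
Hence $|\int P_1\partial_ek|\leq CL^3\sqrt\rho\,\norm{k}_{C^2}$ for every unit vector $e$. In particular, if $k,k'$ are smooth probability densities supported in the ball of radius $1/4$, then comparing each with $k*k'$ gives
\begin{equation}\label{two densities}
\Big|\int P_1k-\int P_1k'\Big|\leq CL^3\sqrt\rho\,(\norm{k}_{C^2}+\norm{k'}_{C^2}).
\end{equation}

3) Fix a smooth probability density $\chi$ supported in the unit ball, and let $k_0$ be its push-forward under multiplication by $r/(4L)$. Let $P'\in\mathcal P$. Since $P$ is similar to $P'$, with some matrix $M$, we have
$$
\int P'k_0=\int P(M\xi)k_0(\xi)\,d\xi+O(\rho)=\int P_1k+O(\rho),
$$
where $k$ is the push-forward of $\chi$ under $M/(4L)$. This density is supported in the ball of radius $1/4$, and $\norm{k}_{C^2}\leq CL^{2d+4}$. By \eqref{two densities}, the numbers $\int P'k_0$ differ by at most $CL^{2d+7}\sqrt\rho=C/L$.
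\end{proof}

\subsection{Parameters and coordinates}\label{sec: coord}
Let $v\in E^u$ be given by Lemma~\ref{lem: dioph}, let $K=K(v)$ be given by Theorem~\ref{sweeping}, and let $\kappa$ be given by Lemma~\ref{lem: homog}. For a large number $m$, put
$$
\eta=L^{-m},\qquad q=\lceil\eta^{-4}\rceil,\qquad R=2|v|q^K+1 .
$$
Let $T$ be the least integer with
\begin{equation}\label{choice of T}
(\Lambda^{-T}R)^\beta\leq\eta^4 .
\end{equation}
Then $\Lambda^T\leq CL^{m'}$, where $m'=4m(K+1/\beta)$. We take $\eps=1/((6N+5)m')$. For any fixed $C$ and large $L$ we then have
\begin{equation}\label{distortion}
C\Lambda^{2\eps T}\leq L^{1/(3N+2)},\qquad CR^\eps\leq q,\qquad T\leq L .
\end{equation}

We write $X\ll Y$, or $X=O^*(Y)$, if $|X|\leq CL^cY$ with an exponent $c$ depending {\em only on $N$}. We choose $m$ so large that each of the finitely many bounds $O^*(\eta^\beta)$ below is at most $L^{-\kappa}$ for large $L$. The number $a$ is chosen last. Thus $m$, $\eps$ and $a$ depend only on $h$.

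Put
$$
\Theta(w)=\pi^sw_{-T}+\pi^cw+\pi^uw_T,\qquad z(w)=\pi^uw_T .
$$
The function $z$ is a global coordinate on each unstable leaf. Its level sets, and their images at all times $j\leq T$, are $\frac1{100}$-Lipschitz graphs over $E^{cs}$. In particular, the unstable leaf through a point $w$ meets the level set through a point $w'$ exactly once, within $3|w-w'|$ of both points. Furthermore,
\begin{equation}\label{tube}
|w_j-x_j|\leq C\Lambda^{\eps(j-i)}\big(|w_i-x_i|+|z(w)-z(x)|\big),\qquad i\leq j\leq T .
\end{equation}
To see this, take $\tilde w\in W^u(x)$ with $z(\tilde w)=z(w)$. Up to time $T$, its orbit stays within $2|z(w)-z(x)|$ of that of $x$. On the images of a level set of $z$, each step expands the coordinate $\pi^{cs}$ by at most $\Lambda^\eps$. This gives \eqref{tube}. All these statements have time-reversed versions.

Let $J^u(w)$ be the absolute value of the determinant of $Dg:E^u(w)\to E^u(w_1)$, both spaces being identified with $E^u$ by $\pi^u$. By Lemma~\ref{lem: leaves}, $\log J^u$ is uniformly $\beta$-H\"older. We write $\Jac$ for the absolute value of the Jacobian determinant.

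\begin{lem}\label{lem: theta}
The map $\Theta$ is a diffeomorphism of $\R^N$ with $3$-Lipschitz inverse. If $\Theta(w)-\Theta(x)\ll\eta^2$, then $w_j-x_j\ll\eta^2$ for all $|j|\leq T$. The latter property implies
$$
\Jac\Theta(w)=(1+O^*(\eta^\beta))\Jac\Theta(x).
$$
\end{lem}

\begin{proof}
Let $U(w):E^u\to E^u$ represent $Dg^T|_{E^u(w)}$ via $\pi^u$. Similarly, let $S(w):E^s\to E^s$ represent $Dg^{-T}|_{E^s(w)}$. Their inverses have norm at most $\Lambda^{-T}$. By \eqref{rates},
$$
\pi^uDg^T(w)=U(w)\big(\pi^u\Pi^u_w+O(\Lambda^{-T/2})\big),
$$
and likewise for $\pi^sDg^{-T}(w)$. Hence
$$
D\Theta(w)=(S(w)\oplus I\oplus U(w))\big(\pi^s\Pi^s_w+\pi^c+\pi^u\Pi^u_w+O(\Lambda^{-T/2})\big).
$$
The cones are narrow, so the last factor is within $1/2$ of the identity. Thus $\norm{D\Theta^{-1}}\leq3$, and Hadamard's global inverse function theorem gives the first claim.

The second claim follows from \eqref{tube} with $i=0$ and its time reversal. For the third, note that $|\det U(w)|=\prod_{0\leq j<T}J^u(w_j)$, with a similar formula for $S(w)$. Now use H\"older continuity, together with $T\leq L$ and $\Lambda^{-T/2}\leq\eta^2$.
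\end{proof}

\subsection{Moving a profile along a leaf}
Fix a smooth probability density $\omega$ supported in the unit ball of $E^s\oplus E^u$. The {\em profile} of $F$ at $x$ is the function
$$
P_x(\xi)=\int F\circ\Theta^{-1}\big(\Theta(x)+\eta^2\zeta+\eta^3\xi\big)\,\omega(\zeta)\,d\zeta,\qquad\xi\in E^c .
$$
The family of profiles is closed under translations of $\xi$. Also $P_{x+n}=P_x$ for $n\in\Z^N$, since $\Theta(w+n)-\Theta(w)$ does not depend on $w$.

\begin{lem}\label{lem: move}
Let $x'$ lie on the stable or unstable leaf of $x$, with $|x'-x|\leq R$. There is $M\in GL(E^c)$ with $\norm{M^{\pm1}}\leq L^{1/(3N+2)}$ such that
$$
\int\big(P_{x'}(M\xi)-P_x(\xi)\big)k(\xi)\,d\xi\ll\eta^\beta\norm{k}_{\Lip}
$$
for all $k$ supported in the ball of radius $L$.
\end{lem}

\begin{proof}
By symmetry we may assume that $x'\in W^u(x)$. Let $\sigma$ be the diffeomorphism of $\R^N$ which sends $w$ to the point $w'\in W^u(w)$ with
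$$
z(w')=z(w)+z(x')-z(x).
$$
Write $\Theta(w)=\Theta(x)+\eta^2\zeta+\eta^3\xi$, and let $(\zeta,\xi)$ range over the box $\Omega=\{|\zeta|\leq2,\ |\xi|\leq2L\}$. Put $\Delta_j=w_j-x_j$ and $\Delta'_j=w'_j-x'_j$.

{\bf Step 1: the orbits stay close.} By Lemma~\ref{lem: theta}, $\Delta_j\ll\eta^2$ for $|j|\leq T$. The level set of $z$ through $w'$ passes within $6\eta^2$ of $x'$, so $|w'-w|\leq CR$. Hence
\begin{equation}\label{past}
|w'_{-j}-w_{-j}|+|x'_{-j}-x_{-j}|\leq C\Lambda^{-j}R,\qquad j\geq0 .
\end{equation}
In particular $\Delta'_{-T}=\Delta_{-T}+O(\eta^4)$. Now \eqref{tube} with $i=-T$ gives $\Delta'_j\ll\eta^2$ for $|j|\leq T$.

{\bf Step 2: $\sigma$ is almost linear.} For $-T\leq j<T$ we have
$$
\Delta_{j+1}=Dg(x_j)\Delta_j+O^*(\eta^4).
$$
Decompose this equation along the invariant splitting at $x_j$. Iterate the stable and center components forward from time $-T$, and the unstable component backward from time $T$. By \eqref{rates}, the vectors $\Pi^s_x\Delta_0$ and $\Pi^u_x\Delta_0$ are $O^*(\eta^4)$, and
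$$
\pi^c\Delta_0=B\,\pi^c\Pi^c_{x_{-T}}\Delta_{-T}+O^*(\eta^4).
$$
Here $B\in GL(E^c)$ represents $Dg^T:E^c(x_{-T})\to E^c(x)$ via $\pi^c$, so that $\norm{B^{\pm1}}\leq C\Lambda^{\eps T}$. The same formula holds with primes. By \eqref{choice of T}, \eqref{past} and Lemma~\ref{lem: leaves}, the projections at $x_{-T}$ and $x'_{-T}$ differ by $O(\eta^4)$. Therefore
$$
\pi^c\Delta'_0=M\pi^c\Delta_0+O^*(\eta^4),\qquad M=B'B^{-1}.
$$
The bound on $M^{\pm1}$ follows from \eqref{distortion}.

Write $\Theta(w')=\Theta(x')+\eta^2\zeta'+\eta^3M\xi'$. We have just shown that $\xi'-\xi\ll\eta$. The $E^u$-components of $\zeta$ and $\zeta'$ agree, and their $E^s$-components differ by $O(\eta^2)$ by Step 1. So the diffeomorphism $\hat\sigma:(\zeta,\xi)\mapsto(\zeta',\xi')$ is $O^*(\eta)$-close to the identity on $\Omega$.

{\bf Step 3: the Jacobian is almost constant.} Conjugate $\sigma$ to the remote past. Since the evolution preserves volume, this does not change its Jacobian. The conjugated map preserves each plane parallel to $E^u$, so its Jacobian equals its Jacobian along that plane. On each leaf it is a translation in the coordinate $z$. Hence
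$$
\Jac\sigma(w)=\prod_{j<T}\frac{J^u(w_j)}{J^u(w'_j)} .
$$
By \eqref{past}, the factors with $j<-T$ contribute $1+O(\eta^4)$. By Step 1, replacing $w,w'$ by $x,x'$ in the remaining factors changes their product by a factor $1+O^*(\eta^\beta)$. Applying Lemma~\ref{lem: theta} at $x$ and at $x'$, we conclude that
$$
\Jac\hat\sigma=J_0(1+O^*(\eta^\beta))\quad\text{on }\Omega,
$$
for a constant $J_0$.

{\bf Step 4: change of variables.} Each of the two integrals in the lemma is the integral of $F$ against a test function on $\R^N$ with support of small diameter. The first two derivatives of $\Theta$ are $O(\Lambda^{2bT})$. So these test functions have norm at most $CL^{m''}\norm{k}_{\Lip}$, where $m''$ depends only on $h$. Choose $a$ so that $L^{m''-a}\leq\eta$ and $RL^{-a}\leq\eta$ for large $L$. We may then replace $F$ by $F^u$, at a cost of $O(\eta\norm{k}_{\Lip})$.

Let $G$ and $G'$ denote $F^u$ written in the coordinates $(\zeta,\xi)$ and $(\zeta',\xi')$ respectively. Put $\hat k(\zeta,\xi)=\omega(\zeta)k(\xi)$. Since $w'\in W^u(w)$, we have $G'\circ\hat\sigma=G+O(\eta)$ on $\Omega$. By Step 2 and Brouwer's theorem, $\hat\sigma(\Omega)$ contains the support of $\hat k$. Thus
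\begin{align*}
\int G'\hat k&=\int_\Omega(G'\circ\hat\sigma)(\hat k\circ\hat\sigma)\Jac\hat\sigma\\
&=J_0\Big(\int G\hat k+O^*(\eta^\beta)\norm{k}_{\Lip}\Big).
\end{align*}
The same computation, with $G=G'=1$ and a fixed smooth probability density $k$, shows that $J_0=1+O^*(\eta^\beta)$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop: key}}
We first show that any two profiles are $(L,\kappa)$-similar. Let $\psi_\tau(x)$ be the point of $W^u(x)$ with $\pi^u\psi_\tau(x)=\pi^ux+\tau v$. By Lemma~\ref{lem: leaves}(ii) and \eqref{distortion}, this homotopy satisfies the hypotheses of Theorem~\ref{sweeping}. So, modulo $\Z^N$, any two points are joined by $N$ moves of size at most $R$ along unstable leaves, and $N+1$ jumps of size $O(\eta^4)$.

Consider a jump from $x$ to $x'$. Move along $W^u(x)$ until $\pi^u\Theta$ equals $\pi^u\Theta(x')$. Then move along a stable leaf until $\pi^s\Theta$ equals $\pi^s\Theta(x')$. Both moves have size $O(\eta^4)$. The second changes $\pi^u\Theta$ by $O(\eta^4)$, since stable leaves contract. We therefore arrive at a point $x''$ with $\Theta(x'')-\Theta(x')=O(\eta^4)$. By the definition of profiles,
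$$
\int(P_{x''}-P_{x'})k\ll\eta\norm{k}_{\Lip}
$$
for $k$ supported in the ball of radius $L$.

Altogether we apply Lemma~\ref{lem: move} at most $3N+2$ times. All partial products of the resulting matrices, and their inverses, have norm at most $L$. If $k$ is supported in the unit ball, its push-forwards under these products are supported in the ball of radius $L$ and have norm $O^*(\norm{k}_{\Lip})$. So the total error is $O^*(\eta^\beta)\norm{k}_{\Lip}$. By the choice of $m$, this proves \eqref{similar}.

By Lemma~\ref{lem: homog}, there are a density $k_0$ and a number $c_0\in[-1,1]$ with $\int P_xk_0=c_0+O(1/L)$ for all $x$. Put $\tilde F=F\circ\Theta^{-1}$. We have thus found a probability measure $\mu$, supported in the ball of radius $2\eta^2$ in $\R^N$, such that
\begin{equation}\label{averages}
\int\tilde F(y+e)\,d\mu(e)=c_0+O(1/L)\qquad\text{for all }y\in\R^N .
\end{equation}

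Let $G$ be periodic with $\norm{G}_{\Lip}\leq1$. Fix a smooth compactly supported $\chi\geq0$ whose integer translates sum to $1$, and put
$$
\tilde G=\Big(\frac{\chi G}{\J\!}\Big)\circ\Theta^{-1},\qquad\text{where }\J=\Jac\Theta .
$$
Then $\int_\TT(F-c_0)G=\int_{\R^N}(\tilde F-c_0)\tilde G$. By Lemma~\ref{lem: theta}, translating $\tilde G$ by a vector of length at most $2\eta^2$ changes it by $O^*(\eta^\beta)$ in $L^1$. Averaging these translations with respect to $\mu$, and using \eqref{averages}, we obtain
$$
\int_\TT(F-c_0)G=O(1/L).
$$
Taking $G=1$ shows that $c_0=\int_\TT F+O(1/L)$. This concludes the proof. \qed

\section{Slow decay of correlations}

In this section we prove Theorem~\ref{thm: slow}. Write $e_k(x)=\exp(2\pi i\,k\cdot x)$ for $k\in\Z^N$. Then $e_k\circ h^{-t}=e_{Ak}$, where $A$ is the transpose of $h^{-t}$. The idea is to keep a frequency near the center of $A$ by small corrections, each of which spoils only a small part of the torus.

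Since $h$ is ergodic and not hyperbolic, $A$ has an invariant plane $V$ on which it is conjugate to a rotation. This plane contains no nonzero integer vector, since such a vector would be periodic. Fix $0\neq u\in V$. Given a large $n$, put $\lambda=n^{r+1}$, and let $k_j$ be an integer vector nearest to $\lambda A^ju$. Then $|k_j|$ is comparable to $\lambda$, and the integer vectors
$$
\ell_j=k_j-Ak_{j-1}
$$
range over a finite set independent of $n$.

If $\ell_j=0$, let $\phi_j$ be the identity. Otherwise $\ell_j\notin V$, so the distance from $Ak_{j-1}$ to the line $\R\ell_j$ is at least $c\lambda$. Hence there is $w_j\in\R^N$ with
$$
\ell_j\cdot w_j=0,\qquad Ak_{j-1}\cdot w_j=1,\qquad|w_j|=O(1/\lambda).
$$
Choose a smooth $1$-periodic function $\varphi$ with $\varphi(y)=y$ on $[0,1-1/(4n)]$ and $\norm{\varphi}_{C^r}=O(n^r)$. Put
$$
\phi_j(x)=x-\varphi(\ell_j\cdot x)w_j .
$$
This is a volume preserving shear, at $C^r$-distance $O(1/n)$ from the identity. Its inverse is obtained by changing the sign. Hence $e_{Ak_{j-1}}\circ\phi_j^{-1}=e_{k_j}$ outside a set of measure $1/(4n)$. By induction, for $j\leq n$ we have $e_{k_0}\circ(f^{(j)})^{-1}=e_{k_j}$ outside a set of measure $1/4$, and so
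\begin{equation}\label{slow}
|C(e_{-k_j},e_{k_0};f^{(j)})|\geq1/2 .
\end{equation}
Since $\norm{e_{k_j}}_{\Lip}=O(n^{r+1})$, this proves (i).

For (ii), we concatenate blocks of kicks of this kind. Suppose that the first $i-1$ blocks have total length $n'$ and total evolution $f$. For the $i$-th block, use the construction above with $r+i$ in place of $r$, and with a very large $n$. Put $G_i=e_{-k_n}$ and $G_i'=e_{k_0}\circ f$. By \eqref{slow}, their correlation at time $n'+n$ is at least $1/2$ in absolute value. Since $f$ is already fixed, their $C^i$-norms grow only polynomially in $n$. So we can take $n$ so large that
$$
a_{n'+n}\norm{G_i}_{C^i}\norm{G'_i}_{C^i}\leq1/i ,
$$
and that the new kicks are as close to the identity in $C^{r+i}$ as we wish.

Suppose that for the resulting sequence $C(F_1,F_2;f^{(n)})=O(a_n)$ for every pair of smooth observables. By the uniform boundedness principle for bilinear forms on Fr\'echet spaces, there would be $l$ and $C$ with
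$$
|C(F_1,F_2;f^{(n)})|\leq Ca_n\norm{F_1}_{C^l}\norm{F_2}_{C^l}
$$
for all $n$, $F_1$ and $F_2$. The pairs $G_i,G_i'$ violate this for large $i$. \qed

\end{document}
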